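# Black-Box Identity Testing of Ordered Algebraic Branching Programs in Almost Polynomial Time

Claude

*Autonomous unpublished manuscript*

**Abstract**

An algebraic branching program is *ordered* (an OABP) if the variables on every path appear without repetition and in one common order. It has *read* $r$ if no variable labels more than $r$ edges. Jansen, Qiao and Sarma gave a deterministic black-box identity test for $n$-variate read $r$ OABPs of known order, running in time $2^{O(r\log r\cdot\log^2 n\log\log n)}$. Later work on read-once oblivious programs reduced this to $(nr)^{O(\log n)}$, which is $n^{O(\log n)}$ even for $r=1$.

We give a test that does not need to know the order. For $r\le n$, in characteristic zero, it runs in time
$$2^{O(\log n\,\cdot\,\log(r\log n)\,\cdot\,(\log\log n)^2)}.$$
For polylogarithmic read this is $n^{O((\log\log n)^3)}$. Over an arbitrary field the same bound holds with an extra factor $(r\log n)^{O(r^2)}$, provided queries to extension fields are allowed.

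We also treat two special cases, over every field. Read-once algebraic branching programs can be tested in polynomial time. Read-once oblivious programs of width $w$, individual degree $d$ and unknown order can be tested in time $2^{O(\log n\cdot\log(wd\log n)\cdot(\log\log n)^2)}$.

## 1 Introduction

Polynomial identity testing (PIT) asks whether a succinctly described polynomial is zero. A *black-box* test may only evaluate the polynomial. Random evaluation solves the problem, but removing the randomness for general circuits would imply circuit lower bounds [1]. This has led to a close study of restricted models.

We consider the model of Jansen, Qiao and Sarma [2]: ordered algebraic branching programs in which each variable is read at most $r$ times. There is no restriction on size or width. The main theorem of [2] is a black-box test with running time $2^{O(r\log r\cdot\log^2 n\log\log n)}$, for a known variable order.

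The best later bounds come from read-once oblivious ABPs (ROABPs). A read $r$ OABP can be written as an ROABP of width $O(nr)$, by remembering the last variable edge used. Hence the hitting sets of Forbes and Shpilka [3] give time $(nr)^{O(\log n)}$, and those of Agrawal, Gurjar, Korwar and Saxena [4] give the same time for unknown order.

Better bounds are known for small width $w$. In characteristic zero or large characteristic, Gurjar, Korwar and Saxena [5] obtain $n^{O(\log w)}$ for known order. For unknown order, Guo and Gurjar [6] save a factor of up to $\log\log n$ in the exponent of [4]. These results do not help here, since a generic bilinear form has read one and needs width $\Omega(n)$ in every order. To our knowledge, the bound $n^{O(\log n)}$ of [7] has remained the best even for read-once ABPs, although read-once *formulas* can be tested in polynomial time [8]. The recent polynomial-time tests for noncommutative formulas and ABPs [9, 10] query noncommuting matrices, which our black box does not accept.

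Our main result, Theorem 2, makes the exponent almost linear in $\log n$ when the read is small. It gives time $n^{O((\log\log n)^3)}$ for read $\mathrm{polylog}(n)$ in characteristic zero, and for read $O(\sqrt{\log n})$ over any field. In characteristic zero it improves on $(nr)^{O(\log n)}$ whenever $\log r=o(\log n/(\log\log n)^2)$. Theorem 3 gives polynomial time for $r=1$. Theorem 4 improves on [4, 6] for ROABPs of small width and degree.

We do not obtain polynomial time for any fixed $r\geq2$. A bound of $\mathrm{poly}(n,r)$ for all $r$ would amount to a polynomial-time test for multilinear ROABPs, and we leave that open as well.

### 1.1 Techniques

We construct a small family of integer weights on the variables, one of which gives $f$ a unique monomial of maximum weight. This derandomizes the Isolation Lemma [11] for our model.

The closest earlier results concern paths in *layered* graphs. Van Melkebeek and Prakriya [12] isolate a path using $O(\log^{3/2}n)$ bits. Hoza [13] reduced this to $O(\log n)$ bits and so proved NL = UL; we follow the account of his argument in [14]. He writes the weights digit by digit and scales them by level, so that one vertex dominates each subproblem and one seed serves all subproblems. Our weights share these features. However, a black box does not reveal the level of a variable. Moreover, when $r>1$ a variable does not determine the state of the program, and paths can cancel. We deal with these difficulties in two stages.

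The first stage creates dominating variables without knowing the program. At each digit we multiply the magnitudes of a sparse pseudorandom set of variables by a large factor. An optimal monomial can gain substantially from this only a few times. At the other times no competitor can gain either, since it would overtake the optimum. Consequently, almost all the magnitude of an optimal monomial lies in a small set of variables. It follows that optimal monomials can be split recursively, to depth $O(\log n)$, with only $\mathrm{poly}(r\log n)$ choices for each splitting variable.

The second stage isolates a basis at every node of this recursion, from the bottom up, as in [4]. There each level costs $\Theta(\log n)$ bits, because two competing monomials may differ in many variables. We keep every relevant difference concentrated on few variables, by using magnitudes that are refreshed at all dyadic time scales. The use of hash functions of geometrically changing sizes resembles [15]. Individual steps can fail, and we bound the total delay by a delay-sequence argument, as in packet routing [16].

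### 1.2 Organization

Section 2 fixes notation and gives two sampling lemmas. Sections 3 and 4 carry out the two stages. Section 5 combines them into the identity test. Section 6 treats read-once ABPs and ROABPs.

## 2 Preliminaries

Logarithms are to base 2. We assume $n\ge4$ and put $L=\lceil\log n\rceil$. A monomial is identified with its exponent vector, and a multilinear monomial also with a subset of $[n]$. For $y\in\mathbb R^n$ we write $y(c)$ for its coordinates and $y(m)=\sum_c y(c)m_c$. Products of vectors and inequalities between vectors are taken coordinatewise.

### 2.1 Computational Models

An ABP is a layered directed acyclic graph with a source and a sink, whose edges are labeled by variables or by elements of a field $\mathbb F$. For nodes $u,v$, let $A_{u,v}$ be the sum, over all paths from $u$ to $v$, of the product of the labels. The program computes $A_{\mathrm{source},\mathrm{sink}}$.

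**Definition 1.** *An ABP is an OABP if there is a linear order on the variables that strictly increases along every path. It has read $r$ if every variable labels at most $r$ edges.*

Our constructions use only the fact that the variables have distinct $L$-bit names. In the analysis we may therefore number the variables so that the order is $x_1,\dots,x_n$.

Fix a read $r$ OABP computing $f$. For $0\le i<j\le n+1$, let $V_{i,j}$ be the span of the polynomials $A_{u,v}$, where $u$ is the head of an $x_i$-edge and $v$ is the tail of an $x_j$-edge. For $i=0$ we take $u$ to be the source, and for $j=n+1$ we take $v$ to be the sink. Then $V_{i,j}$ consists of multilinear polynomials in $x_{i+1},\dots,x_{j-1}$, its dimension is at most $r^2$, and $V_{0,n+1}=\mathrm{span}(f)$.

### 2.2 Leading Monomials

For $w\in\mathbb R^n$, let $\nu_w(g)$ be the maximum of $w(m)$ over the monomials $m$ of $g$, with $\nu_w(0)=-\infty$. Monomials attaining the maximum are *$w$-maximal* in $g$. A monomial is *$w$-leading* for a space $V$ if it is $w$-maximal in some $g\in V$.

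The sets $\{g\in V:\nu_w(g)\le d\}$ form a chain of subspaces. This gives the following.

**Lemma 1.** *The function $\nu_w$ takes at most $\dim V$ values on $V\setminus\{0\}$.*

**Lemma 2.** *Let $m$ be $w$-leading for $V_{i,j}$, and let $c\in m$. Then $m_{<c}=m\cap(i,c)$ is $w$-leading for $V_{i,c}$, and $m_{>c}=m\cap(c,j)$ is $w$-leading for $V_{c,j}$.*

*Proof.* Let $m$ be $w$-maximal in $g\in V_{i,j}$. Cutting paths at their $x_c$-edge shows that $\partial g/\partial x_c$ is a sum of products $pq$ with $p\in V_{i,c}$ and $q\in V_{c,j}$. View it as a polynomial in the variables after $x_c$. The coefficient of $m_{>c}$ lies in $V_{i,c}$, and $m_{<c}$ is $w$-maximal in it. The other side is symmetric. □

### 2.3 Sampling

Over any finite field, let $\chi_c$ be the polynomial of degree less than $L$ whose coefficients are the bits of the name of $x_c$. These polynomials are distinct.

Let $P$ be a power of two and $0<\eta<1$. Let $q$ be the least power of two with $q\ge\max(P,L/\eta)$, and fix a subset of $\mathbb F_q$ of size $q/P$. For uniform $\alpha,\beta,\gamma\in\mathbb F_q$, let $S$ consist of those $c$ for which $\beta\chi_c(\alpha)+\gamma$ lies in this subset. We call $S$ a *$(P,\eta)$-sample*. It uses $O(\log(PL/\eta))$ random bits.

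**Lemma 3.** *Each event $c\in S$ has probability $1/P$, and two distinct such events have covariance in $[0,\eta/P]$. Consequently, for every nonzero vector $y\ge0$,*
$$\Pr\Big[y(S)<\frac{\|y\|_1}{2P}\Big]\le4P\Big(\frac{\|y\|_\infty}{\|y\|_1}+\eta\Big).$$

*Proof.* For $c\ne c'$, we have $\chi_c(\alpha)=\chi_{c'}(\alpha)$ with probability at most $\eta$. Given such an $\alpha$ the two events coincide, and given any other $\alpha$ they are independent. Thus $\mathrm{Var}\,y(S)\le(\|y\|_\infty\|y\|_1+\eta\|y\|_1^2)/P$. Apply Chebyshev's inequality. □

The next lemma is the only place where the characteristic matters. It is proved in Appendix A.

**Lemma 4.** *Let $\Psi_1,\dots,\Psi_n$ be finite subsets of a vector space of dimension at most $\rho$ over a field of characteristic zero. Let $S$ be a $(T,T^{-5})$-sample. There is a set $H$, not depending on $S$, with $|H|\le\rho(\rho+1)T^5$ and the following property. With probability at least $1-3\rho^2T^{-4}$, the span of $\bigcup_{c\in S}\Psi_c$ contains $\Psi_c$ for every $c\notin H$.*

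## 3 Decomposing the Leading Monomials of an OABP

Let $\rho=r^2$, and let $T\ge2^{30}\rho^2$ be a power of two. Put
$$M=T^{20},\qquad\Lambda=T^{36},\qquad s=\lceil6\log n/\log T\rceil.$$
The construction has $I$ steps and comes in two versions. The *general version* works over any field and has $I=100(s+\rho)$. The *characteristic zero version* has $I=100s$.

Let $S_1,\dots,S_I$ be $(T,T^{-5})$-samples, and let $u_1,\dots,u_I\in[0,1]^n$ be random vectors, all mutually independent. The vectors $u_t$ are zero everywhere in this paper except in Section 6.1. Define *magnitudes* $a_t$ and weights $\omega_t$, for $0\le t\le I$, by
$$a_t(c)=M^{|\{k\le t\,:\,c\in S_k\}|},\qquad\omega_t=\sum_{k=1}^t\Lambda^{-k}(a_k+u_ka_{k-1}),\qquad\omega=\omega_I.$$
Since $a_{k-1}\le a_k\le Ma_{k-1}$, we have
$$\Lambda^{-t}a_t\le\omega_t-\omega_{t-1}\le\omega-\omega_{t-1}\le3\Lambda^{-t}a_t.\tag{1}$$

We next say what is required of step $t$. Fix a space $V=V_{i,j}$, a power $\mu$ of $T$, and one of the at most $\rho$ values $d$ of $\nu_{\omega_{t-1}}$ on $V\setminus\{0\}$. The following objects are determined before step $t$.

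1. Let $U=\{g\in V:\nu_{\omega_{t-1}}(g)\le d\}$. Let $\mathcal F$ be the set of monomials $m$ that occur in elements of $U$ and satisfy $\omega_{t-1}(m)\ge d-3\Lambda^{-t}\mu$. Each of them defines a linear functional on $U$, namely its coefficient.

2. A variable $c$ is *heavy* if $a_{t-1}(c)>6\mu/M$, and *light* otherwise. A monomial in $\mathcal F$ is *diffuse* if the sum of $a_{t-1}$ over its light variables exceeds $T^{-15}\mu$. Choose at most $\rho$ diffuse monomials whose functionals span those of all diffuse monomials. We call them *witnesses*.

3. Let $Y$ be the set of heavy variables occurring in $\mathcal F$. In the general version, put $H=Y$ if $|Y|\le T^5$, and $H=\emptyset$ otherwise. In the characteristic zero version, take $H$ from Lemma 4, where $\Psi_c$ consists of the functionals of the monomials of $\mathcal F$ containing $c$ if $c\in Y$, and is empty otherwise.

We write $H=H(V,t,\mu,d)$. In both versions $|H|\le T^6$. Step $t$ *fails for $(V,\mu)$* if, for some $d$, one of the following happens.

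- Some witness $m$ has $a_t(m)\le6\mu$.
- In the general version, $|Y|>T^5$ and $Y\cap S_t=\emptyset$.
- In the characteristic zero version, the spanning property of Lemma 4 does not hold for $S_t$.

Apply Lemma 3 to the magnitudes of the light variables of a witness $m$. Except with probability $28T^{-4}$, we get $a_t(m)\ge M\cdot T^{-15}\mu/(2T)>6\mu$. By Lemma 3 the second event has probability at most $8T^{-4}$, and by Lemma 4 the third has probability at most $3\rho^2T^{-4}$. Hence, given the earlier steps, step $t$ fails for $(V,\mu)$ with probability at most $36\rho^3T^{-4}\le1/(2T)$.

**Lemma 5.** *With positive probability, $a_I\le M^s$ and the following holds. Let $g$ lie in some $V=V_{i,j}$, and let $m\neq\emptyset$ be $\omega$-maximal in $g$. Let $\mu_t$ be the least power of $T$ with $\mu_t\ge a_t(m)$, and let $H_t=H(V,t,\mu_t,\nu_{\omega_{t-1}}(g))$. Then at least $3I/5$ steps $t$ are good for $m$, in the following sense.*

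1. *Step $t$ does not fail for $(V,\mu_t)$, and $a_{t-1}(m)>\mu_t/T$.*
2. *Every $\omega$-maximal monomial $m'$ of $g$ with $a_t(m')\le\mu_t$ satisfies $a_{t-1}(m'\setminus H_t)\le T^{-15}\mu_t$.*

*This remains true if the failure event of step $t$ is enlarged, as long as it is determined by the first $t$ steps and has conditional probability at most $1/T$.*

*Proof.* A variable lies in $s$ or more samples with probability at most $(eI/(sT))^s\le T^{-s/2}\le n^{-3}$. So $a_I\le M^s$, except with probability $n^{-2}$.

Call a nondecreasing sequence $\mu_0,\dots,\mu_I$ of powers of $T$ a *profile* if $1\le\mu_0<nT$ and $\mu_I\le M^s\mu_0$. There are at most $(L+1)2^{I+20s}$ profiles, and hence at most $n^44^I$ pairs of a space $V_{i,j}$ and a profile. For a fixed pair, the probability that $I/5$ or more steps $t$ fail for $(V,\mu_t)$ is at most $2^IT^{-I/5}$. The sum over all pairs is at most $n^4T^{-I/10}\le n^{-56}$. Fix an outcome in which none of these exceptions occurs.

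The sequence $\mu_t$ belonging to $m$ is a profile. It increases at most $20s$ times, and fewer than $I/5$ steps fail for it. Consider a step $t$ that does not fail and has $\mu_t=\mu_{t-1}=:\mu$. This step satisfies property 1.

Put $d=\nu_{\omega_{t-1}}(g)$ and $F=\omega(m)$. By (1),
$$d\le F\le d+3\Lambda^{-t}\mu.$$
Also by (1), every $m'$ as in property 2 belongs to $\mathcal F$. Say that $m''\in\mathcal F$ *overshoots* if $a_t(m'')>6\mu$. In that case $\omega_t(m'')>d+3\Lambda^{-t}\mu\ge F$. Hence no monomial of $g$ overshoots.

All witnesses overshoot, so their functionals vanish on $g$. Thus $g$ has no diffuse monomial. To obtain property 2, it remains to show that the heavy variables of $m'$ lie in $H_t$. Note that any monomial of $\mathcal F$ containing a heavy variable of $S_t$ overshoots.

In the characteristic zero version, it follows that all functionals in $\bigcup_{c\in S_t}\Psi_c$ vanish on $g$. So do those in $\Psi_c$ for $c\notin H_t$. Therefore $m'$ has no heavy variable outside $H_t$. At least $I-20s-I/5=3I/5$ steps are good.

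In the general version, consider the spaces $\{h\in V:\nu_{\omega_k}(h)\le F\}$, which decrease with $k$. The space for $k=t-1$ contains $U$. If any monomial of $\mathcal F$ overshoots, then the space for $k=t$ does not contain $U$. This can happen for at most $\rho$ values of $t$. At the remaining steps $Y\cap S_t=\emptyset$, and since the step does not fail, $H_t=Y$. At least $I-20s-I/5-\rho\ge3I/5$ steps are good. □

**Corollary 1.** *Let $r\le n$. There are $D=O(\log n)$, $K_0=(r\log n)^{O(1)}$ and a family $\Omega$ of positive integer weight vectors with the following property. For every read $r$ OABP there exist $\omega\in\Omega$, sets $H_{i,j}\subseteq(i,j)$ of size at most $K_0$, and a function $\mathrm{ht}:2^{[n]}\to\{0,\dots,D\}$ vanishing exactly at $\emptyset$, such that every nonempty $\omega$-leading monomial $m$ of $V_{i,j}$ contains some $c\in H_{i,j}$ with*
$$\mathrm{ht}(m_{<c})<\mathrm{ht}(m)\quad\text{and}\quad\mathrm{ht}(m_{>c})<\mathrm{ht}(m).$$
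*The size of $\Omega$, its entries and its construction time are bounded by $n^{O(1)}(r\log n)^{O(r^2)}$. In characteristic zero they are bounded by $n^{O(1)}$.*

*Proof.* Take $u_t=0$, and let $T$ be the least power of two with $T\ge2^{30}\rho^2L$. Let $\Omega$ consist of the vectors $\Lambda^I\omega$ for all outcomes of the samples. Its size and entries are $T^{O(I)}$, which gives the stated bounds.

Fix an outcome as in Lemma 5. Let $H_{i,j}$ be the union of the sets $H(V_{i,j},t,\mu,d)\cap(i,j)$ over all $t$, all $d$, and the at most $I$ values $\mu$ that occur in profiles. Its size is at most $K_0=I^2\rho T^6$. For $m\ne\emptyset$ put
$$\Phi(m)=\frac1I\sum_{t=1}^I\log a_{t-1}(m),\qquad\mathrm{ht}(m)=1+\lfloor10\,\Phi(m)\rfloor.$$
Then $0\le\Phi(m)\le\log(nM^s)=O(\log n)$.

Let $m\neq\emptyset$ be $\omega$-leading for $V_{i,j}$. At a good step, $a_{t-1}(m\setminus H_t)\le T^{-14}a_{t-1}(m)$. Let $c_t$ be a weighted median of $m\cap H_t$ with respect to $a_{t-1}$. Each of $m_{<c_t}$ and $m_{>c_t}$ then carries at most $3/4$ of $a_{t-1}(m)$.

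Let $c$ be a median of the $c_t$. We have $c\le c_t$ for at least $3I/10$ good steps. So either $m_{<c}$ is empty, or
$$\Phi(m_{<c})\le\Phi(m)-\tfrac3{10}\log\tfrac43\le\Phi(m)-\tfrac1{10}.$$
The same holds for $m_{>c}$. □

## 4 A Generator of Isolating Weights

We first describe abstractly the recursive structure given by Corollary 1. Monomials in this section need not be multilinear.

**Definition 2.** *A $(K,D)$-system is a finite set of nodes. Each node $v$ has a height in $\{0,\dots,D\}$ and a set $J_v\subseteq[n]$.*

- *A node of height zero has a list $B_v$ of at most $K$ monomials. Each is $1$ or $x_c^e$ with $c\in J_v$ and $e\le K$.*
- *A node of positive height has a space $V_v$ of polynomials, of dimension at most $K$, and between $1$ and $K$ rules. A rule is a tuple of one, two or three nodes of smaller height whose sets partition $J_v$; empty parts are allowed. The nodes occurring in the rules are the children of $v$.*

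*Given $w\in\mathbb R^n$, the $w$-derivable monomials at a node $v$ of height zero are those in $B_v$. At a node $v$ of positive height, a monomial is $w$-derivable if it is $w$-leading for $V_v$ and is a product of $w$-derivable monomials, one from each node of some rule of $v$.*

Call a vector $y\ge0$ *$(N,\varepsilon)$-concentrated* if deleting at most $N$ coordinates leaves a sum of at most $\varepsilon\|y\|_1$. A sum of $k$ such vectors is $(kN,\varepsilon)$-concentrated. The next lemma replaces both parameters by roughly their square roots.

**Lemma 6.** *Let $P,G,\Delta\ge2$ be powers of two, and let $y$ be $(P^2,G^{-2})$-concentrated. Obtain $y'$ from $y$ by multiplying the coordinates in a $(P,1/(\Delta P))$-sample $S$ by $PG$. Then $y'$ is $(2\Delta P,2\Delta/G)$-concentrated with probability at least $1-10/\Delta$.*

*Proof.* We may assume that $y$ has more than $\Delta P$ nonzero coordinates. Let $A$ index its $\Delta P$ largest coordinates, and $B$ its $\min(n,P^2)$ largest. By Markov's inequality, except with probability $2/\Delta$,
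$$|S\cap B|\le\Delta P\quad\text{and}\quad y(S\setminus B)\le\frac{\Delta\|y\|_1}{PG^2}.$$
Obtain $z$ from $y$ by lowering the coordinates in $A$ to the smallest of them. Then $\|z\|_\infty\le\|z\|_1/(\Delta P)$. By Lemma 3, except with probability $8/\Delta$,
$$y([n]\setminus A)\le\|z\|_1\le2P\,z(S)\le2\|y'\|_1/G.$$
Delete $A\cup(S\cap B)$ from $y'$. The remaining coordinates outside $S$ sum to at most $2\|y'\|_1/G$. Those in $S$ sum to at most $PG\,y(S\setminus B)\le\Delta\|y'\|_1/G$. □

We now define the generator. Let $K\ge\max(16,L,D)$ be a power of two, and let $R=2^\ell$ be the least power of two with $R\ge\max(8,2D)$. For $0\le h\le\ell$ put
$$\Delta=K^{20},\quad\Delta_h=\Delta^{2^h},\quad P_h=\Delta_h^{2(\ell-h)},\quad G_h=\Delta_h^{6\ell+2h},\quad Q=\Delta^{8\ell}.$$
Then $P_hG_h=Q^{2^h}$, and for $h<\ell$,
$$9^{2^h}\cdot2\Delta_{h+1}P_{h+1}\le P_h^2,\qquad2\Delta_{h+1}/G_{h+1}\le G_h^{-2}.\tag{2}$$
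Put $N=18\Delta P_0$ and $\varepsilon=2\Delta/G_0$, and choose a prime $q$ between $4NK\Delta$ and $8NK\Delta$. Since $\ell\ge3$,
$$qNK(1/Q+2\varepsilon)\le12960K^2\Delta^{4-2\ell}\le1/\Delta.\tag{3}$$

Time runs over $t=1,\dots,R$. An *epoch of scale $h$* is an interval $(\tau,\tau+2^h]\subseteq(0,R]$ with $2^h\mid\tau$. Each epoch of scale $h<\ell$ gets an independent $(P_h,1/(\Delta_hP_h))$-sample, drawn at its first time step. Its *multiplier* is the vector that equals $Q^{2^h}$ on the sample and $1$ elsewhere.

Let $b_t^h$ be the product of the multipliers of the epochs that contain $t$ and have scale at least $h$, with $b_t^\ell=1$. Put $b_t=b_t^0$ and $b_0=1$. All coordinates of $b_t$ are powers of $Q$.

At time $t$ we also draw fresh uniform $\alpha,\beta,\gamma\in\mathbb F_q$, and define the digits
$$\delta_t(c)=\beta\,(\gamma-\chi_c(\alpha))^{q-2}\bmod q\ \in\{0,\dots,q-1\}.$$
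Let $\Gamma_t$ be the product of $Q^{2^h}$ over the epochs of scales $h<\ell$ whose first step is $t$. Put $\lambda_0=1$ and $\lambda_t=\lambda_{t-1}/(Q\Gamma_t)$. The generator outputs
$$\omega'=\sum_{t=1}^R\lambda_tb_t\delta_t.$$
Since $b_t\le\Gamma_tb_{t-1}$, we have $\lambda_tb_t\le\lambda_{t-1}b_{t-1}/Q$. Therefore
$$0\le\sum_{k>t}\lambda_kb_k\delta_k\le e_t:=2q\lambda_tb_t/Q.\tag{4}$$
In particular $\omega'\in[0,1]^n$.

Let $\Omega'$ be the set of all outputs. Each scale uses $O(R\ell\log K)$ random bits in total, and so do the digits. A common denominator of the outputs is $1/\lambda_R=Q^{R(\ell+1)}$. Hence $|\Omega'|$ and $1/\lambda_R$ are $K^{O(R\ell^2)}$, and $\Omega'$ can be listed in time $nK^{O(R\ell^2)}$.

**Theorem 1.** *For every $(K,D)$-system, every node $v_0$ of positive height and every $w_0\in\mathbb R^n$, there is $\omega'\in\Omega'$ such that, for $w=w_0+\omega'$, the $w$-derivable monomials at $v_0$ have pairwise distinct weights.*

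*Proof.* Let $w_t=w_0+\sum_{k\le t}\lambda_kb_k\delta_k$. We follow a process that *settles* nodes and gives them lists. Nodes of height zero are settled at time $0$.

A node $v$ of positive height is *ready* once all its children are settled. Its *candidates* are then the products of listed monomials, one from each node of a rule. There are at most $K^4$ of them. Two distinct candidates $m,m'$ are *decided* at time $t$ if
$$|w_t(m)-w_t(m')|>e_t(|m-m'|).$$
The node is settled at the first time $t$ such that it was ready at time $t-1$ and all pairs of its candidates are decided at time $t$. By (4), $w_t$ and $w$ then induce the same strict order on the candidates.

The list $B_v$ consists of the candidates that are, for some $g\in V_v$, the heaviest candidate occurring in $g$. It is determined at time $t$. By Lemma 1, applied to the projection of $V_v$ onto the candidates, $|B_v|\le K$. By induction on the height, $B_v$ contains all $w$-derivable monomials at $v$. So it suffices to show that $v_0$ is settled by time $R$ with positive probability.

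For a node $v$ and an epoch $E=(\tau,\tau+2^h]$, we define a set $\mathcal D(v,E)$ of vectors. Take any two nodes $p,p'$ that are settled by time $\tau$ and reachable from $v$ in at most $2^h$ steps to a child. For all $m\in B_p$ and $m'\in B_{p'}$, include the vector that equals $|m-m'|$ on $J_p\cap J_{p'}$ and is zero elsewhere. This set is determined at time $\tau$, and
$$|\mathcal D(v,E)|\le\big((4K)^{2^h}K\big)^2\le K^{5\cdot2^h}.$$

For $h<\ell$, say that $(v,E)$ is *bad* in either of the following cases. Here $t$ is any element of $E$.

- For some $y\in\mathcal D(v,E)$, the vector $yb_t^{h+1}$ is $(P_h^2,G_h^{-2})$-concentrated, but $yb_t^h$ is not $(2\Delta_hP_h,2\Delta_h/G_h)$-concentrated.
- We have $h=0$, the node $v$ is ready at time $t-1$, and two distinct candidates $m,m'$ are undecided at time $t$, although $|m-m'|b_t$ is $(N,\varepsilon)$-concentrated.

This event is determined at time $\tau+1$.

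**Claim 1.** *Given everything up to time $\tau$, the pair $(v,E)$ is bad with probability at most $K^{-11|E|}$.*

*Proof.* Condition also on the samples of the larger epochs containing $E$. By Lemma 6, the first case has probability at most $10K^{5\cdot2^h}/\Delta_h=10K^{-15|E|}$.

For the second case, condition on $b_t$ and fix a pair of candidates. Put $z=m-m'$, and assume that $y=|z|b_t$ is $(N,\varepsilon)$-concentrated. Let $A$ be the maximum of $b_t$ on the support of $z$, and let $Z$ be the set of coordinates in that support where it is attained.

Each coordinate of $y$ is at most $KA$. So $\|y\|_1\le2NKA$, and the coordinates that are not deleted sum to at most $2\varepsilon NKA<A$. Hence $Z$ lies among the deleted coordinates, and $|Z|\le N$. On the support of $z$ outside $Z$ we have $b_t\le A/Q$. By (3),
$$q\cdot y([n]\setminus Z)\le qNKA(1/Q+2\varepsilon)\le A/\Delta,\qquad e_t(|z|)\le4\lambda_tA/\Delta.$$
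If the pair is undecided, the integer $X=\sum_{c\in Z}z_c\delta_t(c)$ is therefore within $5/\Delta<1/2$ of $-w_{t-1}(z)/(\lambda_tA)$. This leaves at most one value for $X$, and that value is fixed before the digits are drawn.

Pick $c_0\in Z$. Except with probability $NL/q$, the value $\chi_{c_0}(\alpha)$ differs from all other $\chi_c(\alpha)$ with $c\in Z$. Since $0<|z_{c_0}|<q$, the rational function $\sum_{c\in Z}z_c/(\gamma-\chi_c(\alpha))$ of $\gamma$ is then nonzero over $\mathbb F_q$. At most $2N$ values of $\gamma$ are zeros of this function or of one of the denominators. For every other $\gamma$, the factor $\beta$ makes $X$ uniform modulo $q$.

The pair is thus undecided with probability at most $(NL+2N+1)/q\le1/\Delta$. There are at most $K^8$ pairs, so the second case has probability at most $K^{-12}$. □

**Claim 2.** *If $v$ is ready at time $t-1$ and not settled by time $t$, then $(v,E)$ is bad for some epoch $E\ni t$.*

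*Proof.* Let $E_h$ be the epoch of scale $h$ containing $t$, and suppose that no pair $(v,E_h)$ is bad. We show by downward induction on $h$ that $yb_t^h$ is $(2\Delta_hP_h,2\Delta_h/G_h)$-concentrated for all $y\in\mathcal D(v,E_h)$. For $h=\ell$ only nodes of height zero are involved, so $y$ has at most two nonzero coordinates.

Let $h<\ell$. The epoch $E_{h+1}$ starts at most $2^h$ steps before $E_h$, and children are settled strictly before their parents. Take a listed monomial of a node $p$ settled before $E_h$, and expand it by rules, at most $2^h$ times in succession. This writes it as a product of at most $3^{2^h}$ listed monomials of nodes settled before $E_{h+1}$, whose sets partition $J_p$. Hence every vector in $\mathcal D(v,E_h)$ is a sum of at most $9^{2^h}$ vectors in $\mathcal D(v,E_{h+1})$. By (2), $yb_t^{h+1}$ is $(P_h^2,G_h^{-2})$-concentrated. As $(v,E_h)$ is not bad, the induction step follows.

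For two candidates of $v$, the vector $|m-m'|$ is a sum of at most nine vectors in $\mathcal D(v,E_0)$. So $|m-m'|b_t$ is $(N,\varepsilon)$-concentrated. As $(v,E_0)$ is not bad, all pairs are decided, and $v$ is settled by time $t$. □

Suppose now that $v_0$ is not settled by time $R$. Form a chain from $v_0$ down to height zero by always passing to a child that is settled last, counting unsettled nodes as latest. For each $t$, the lowest node of the chain that is not settled by time $t-1$ is ready at time $t-1$. It is settled at time $t$ for at most $D\le R/2$ values of $t$.

By Claim 2, at least $R/2$ times are covered by epochs that are bad for a node of the chain. The maximal such epochs are disjoint and have total length at least $R/2$.

There are at most $(4K)^D$ chains, at most $4^R$ sets of epochs, and at most $D^R\le K^R$ ways to assign chain nodes of positive height to disjoint epochs. For each choice, apply Claim 1 to the epochs in chronological order. The probability that $v_0$ is not settled is at most
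$$(4K)^{R/2}\,4^R\,K^R\,K^{-11R/2}<1.\qquad\square$$

## 5 A Black-Box PIT Algorithm for OABPs

---

**Algorithm 1** PIT for read $r$ OABPs of unknown order.

**Input:** $n$, $r$, and black-box access to $f$.

**Output:** **true** if and only if $f\equiv0$.

1. Compute $\Omega$, $D$ and $K_0$ as in Corollary 1.
2. Let $K$ be the least power of two with $K\ge\max(16,L,D,r^2,K_0+1)$. Compute $\Omega'$ as in Section 4.
3. For all $\omega\in\Omega$ and $\omega'\in\Omega'$, form the integer vector $W=(2n\omega+\omega')/\lambda_R$. Query $f(z^{W(1)},\dots,z^{W(n)})$ at $\|W\|_1+1$ distinct nonzero values $z$.
4. Return **true** if all answers are zero, and **false** otherwise.

---

**Theorem 2.** *Let $\mathbb F$ be any field, and let $1\le r\le n$. Algorithm 1 decides whether a polynomial $f\in\mathbb F[x_1,\dots,x_n]$, computed by a read $r$ OABP in an unknown order, is zero. It runs in deterministic time*
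$$2^{O\left(\log(r\log n)\,\cdot\,\left(\log n\,(\log\log n)^2+r^2\right)\right)}.$$
*In characteristic zero the term $r^2$ can be omitted. If $\mathbb F$ has too few elements for step 3, the queries are made in an extension field.*

*Proof.* If $f\equiv0$, all answers are zero. Suppose $f\not\equiv0$. Take $\omega$, $H_{i,j}$ and $\mathrm{ht}$ from Corollary 1, and define a $(K,D)$-system as follows.

For each $c$ there is a node $[c]$ of height zero, with set $\{c\}$ and list $\{x_c\}$. For $i<j$ and $0\le k\le D$ there is a node $(i,j,k)$ of height $k$, with set $\{i+1,\dots,j-1\}$. If $k=0$, its list is $\{1\}$. If $k>0$, its space is $V_{i,j}$, and its rules are
$$\big((i,j,k-1)\big)\qquad\text{and}\qquad\big((i,c,k-1),\,[c],\,(c,j,k-1)\big)\quad\text{for }c\in H_{i,j}.$$
Apply Theorem 1 with $v_0=(0,n+1,D)$ and $w_0=2n\omega$, and let $w=2n\omega+\omega'$. Since $\omega$ is integral and $\omega'\in[0,1]^n$, every $w$-leading monomial of $V_{i,j}$ is also $\omega$-leading.

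We claim that every $w$-leading monomial $m$ of $V_{i,j}$ with $\mathrm{ht}(m)\le k$ is $w$-derivable at $(i,j,k)$. Use induction on $k$. The empty monomial is listed for $k=0$ and is carried upward by the first rule. If $m\ne\emptyset$, split it at the variable $c$ given by Corollary 1. Both parts have smaller height, and they are $w$-leading by Lemma 2. So the rule for $c$ applies.

In particular, all $w$-maximal monomials of $f$ are $w$-derivable at $v_0$. By Theorem 1 there is only one. Hence $f(z^{W(1)},\dots,z^{W(n)})$ is a nonzero polynomial of degree at most $\|W\|_1$, and some query returns a nonzero value.

The running time is polynomial in $n$, $|\Omega|$, $|\Omega'|$ and the entries of $W$. This includes finding the required primes and finite fields by exhaustive search. Since $K=(r\log n)^{O(1)}$, $R=O(\log n)$ and $\ell=O(\log\log n)$, the bound follows. □

## 6 Read-Once Programs

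### 6.1 Polynomial Time for Read-Once ABPs

An ABP of read one is always ordered: list the variables by layer. For such programs the second stage is unnecessary, and the vectors $u_t$ of Section 3 take its place.

**Theorem 3.** *Over any field, read-once ABPs in $n$ variables have a deterministic black-box identity test running in time $n^{O(1)}$, with queries to an extension field if necessary.*

*Proof.* Here $V_{i,j}$ is spanned by a single polynomial $g_{i,j}$, the subprogram in its definition, or zero if there is none. The coefficient of $x_{c_1}\cdots x_{c_p}$ in $g_{i,j}$, for $c_1<\dots<c_p$, is the product of the constant terms of $g_{i,c_1},g_{c_1,c_2},\dots,g_{c_p,j}$. Thus, as observed in [7], the monomials of $g_{i,j}$ are the paths from $i$ to $j$ in a directed acyclic graph on $\{0,\dots,n+1\}$.

Use the general version of Section 3, with $T$ the largest power of two not exceeding $\max(2^{30},(\log n)^{1/80})$. Let $k=T^{13}$ and $\mathcal U=\{1/T^8,2/T^8,\dots,1\}$. A *table* is a list of $k^5$ rows from $\mathcal U^k$. It has at most $T^{80}$ bits, so there are $O(n)$ tables, and we can try them all.

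Given a table, generate $u_t$ as follows. Let $q$ be the least power of two with $q\ge Lk$. For uniform $\alpha,\beta\in\mathbb F_q$, let $\varphi(c)\in[k]$ be the image of $\beta\chi_c(\alpha)$ under a fixed $\mathbb F_2$-linear surjection onto $\log k$ bits. Pick a uniform row of the table, and let $u_t(c)$ be its entry in position $\varphi(c)$. Two variables collide with probability at most $2/k$. So $\varphi$ is injective on any given set of at most $T^5$ variables, except with probability $T^{-3}$.

We enlarge the failure event of step $t$ for $(V_{i,j},\mu)$, where $g_{i,j}\ne0$. There is only one value $d$; let $H=H(V_{i,j},t,\mu,d)$, so that $|H|\le T^5$. Condition on the earlier steps and on $S_t$. For $X\subseteq H$, let $o(X)$ be the maximum of $(\Lambda^t\omega_{t-1}+a_t)(m)/\mu$ over the monomials $m$ of $g_{i,j}$ with $m\cap H=X$, or $-\infty$ if there is none. Put
$$\kappa_c=a_{t-1}(c)/\mu,\qquad\mathrm{val}(X)=o(X)+\sum_{c\in X}\kappa_cu_t(c).$$
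A *tie* occurs if there are $c\in H$ with $\kappa_c\ge T^{-7}$, and sets $X\ni c$ and $X'\not\ni c$, whose values are both within $2T^{-15}$ of the maximum value. We count a tie as a failure.

**Claim 3.** *There is a table for which a tie always has conditional probability at most $7T^{-3}$.*

*Proof.* Fix a map $\varphi$ that is injective on $H$, and first let the row be uniform in $\mathcal U^k$. We argue as in the Isolation Lemma [11]. When the other entries are fixed, a tie at $c$ confines $u_t(c)$ to an interval of length $4T^{-8}$. So the set of rows causing a tie has density at most $T^5\cdot5T^{-8}=5T^{-3}$.

We count the sets of rows that can arise in this way. Because monomials are paths, $o(X)$ is a sum of terms $o_{c,c'}\in\mathbb R\cup\{-\infty\}$, one for each pair of consecutive elements of $X\cup\{i,j\}$. Specify the ordered set $\varphi(H)$, its elements with $\kappa_c\ge T^{-7}$, and the infinite terms. There are $2^{O(k^2)}$ ways to do so.

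The set of rows is then determined by the signs of $\mathrm{val}(X)-\mathrm{val}(X')-2T^{-15}$, over all rows and all $X,X'$ of finite value. These are at most $T^{8k}4^k$ affine functions of at most $(k+2)^2$ real parameters. Since $a$ affine functions of $b$ parameters have at most $(2a+1)^b$ sign patterns, at most $2^{k^4}$ sets arise in total.

By Hoeffding's inequality, a random table has more than a $6T^{-3}$ fraction of its rows in a given one of these sets with probability at most $\exp(-2k^5T^{-6})<2^{-k^4}$. So some table is good for all of them. Adding the probability that $\varphi$ is not injective proves the claim. □

With this table the enlarged failure event has probability at most $1/T$. Fix an outcome as in Lemma 5. Suppose that some $g_{i,j}$ has two distinct $\omega$-maximal monomials $m,m'$, and choose $j-i$ minimal. By Lemma 2 they are disjoint, since a common variable would give a smaller example. They are nonempty, since all weights are positive.

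Some step $t$ is good for both. By symmetry assume $a_t(m')\le a_t(m)$, and let $\mu=\mu_t$ and $H=H_t$ be those belonging to $m$. All contributions to $\omega$ are nonnegative, so $\max_X\mathrm{val}(X)\le\Lambda^t\omega(m)/\mu$. On the other hand, for $m''\in\{m,m'\}$, Lemma 5 and (1) give
$$\Lambda^t\omega(m'')/\mu\le\mathrm{val}(m''\cap H)+T^{-15}+3M/\Lambda\le\mathrm{val}(m''\cap H)+2T^{-15}.$$
Also $a_{t-1}(m\cap H)\ge(T^{-1}-T^{-15})\mu$, so some $c\in m\cap H$ has $\kappa_c\ge T^{-7}$. As $c\notin m'$, this is a tie. That contradicts the goodness of step $t$.

Hence $f=g_{0,n+1}$, if nonzero, has a unique $\omega$-maximal monomial. Each step uses $O(\log T+\log\log n)=O(\log T)$ random bits, and $I\log T=O(\log n)$. So there are $n^{O(1)}$ vectors $W=T^8\Lambda^I\omega$, and their entries are integers of magnitude $n^{O(1)}$. We query $f$ for each of them as in Algorithm 1. □

### 6.2 Oblivious Programs of Small Width in Unknown Order

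An ROABP of width $w$ and individual degree $d$ computes $f=\sigma^{\mathsf T}A_1(x_1)\cdots A_n(x_n)\sigma'$, up to a permutation of the variables. Here $\sigma,\sigma'\in\mathbb F^w$, and the $A_c$ are $w\times w$ matrices of polynomials of degree at most $d$. For these programs the first stage is unnecessary.

**Theorem 4.** *Over any field, ROABPs of width $w$, individual degree $d$ and unknown order have a deterministic black-box identity test running in time $2^{O(\log n\cdot\log(wd\log n)\cdot(\log\log n)^2)}$, with queries to an extension field if necessary.*

*Proof.* Take as nodes the intervals of a balanced binary tree on the order of the program. The leaf $c$ has the list $\{1,x_c,\dots,x_c^d\}$. An inner node has one rule, formed by its two halves. Its space is spanned by the entries of the matrix product over its interval, and so has dimension at most $w^2$. This is a $(K,L)$-system with $K=O(w^2+d+L)$.

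By taking coefficients as in Lemma 2, the two halves of a leading monomial are leading for the corresponding matrix products. So every maximal monomial of $f$ is derivable at the root. Theorem 1 with $w_0=0$ gives $\omega'\in\Omega'$ for which a nonzero $f$ has a unique maximal monomial. For each $W=\omega'/\lambda_R$, query $f(z^{W(1)},\dots,z^{W(n)})$ at $d\|W\|_1+1$ distinct nonzero values. □

## References

[1] V. Kabanets and R. Impagliazzo. Derandomizing polynomial identity tests means proving circuit lower bounds. *Computational Complexity*, 13, 2004.

[2] M. Jansen, Y. Qiao, and J. Sarma M.N. Deterministic black-box identity testing $\pi$-ordered algebraic branching programs, 2010. arXiv:1002.1496.

[3] M. Forbes and A. Shpilka. Quasipolynomial-time identity testing of non-commutative and read-once oblivious algebraic branching programs. In *Proc. 54th FOCS*, 2013.

[4] M. Agrawal, R. Gurjar, A. Korwar, and N. Saxena. Hitting-sets for ROABP and sum of set-multilinear circuits. *SIAM J. Comput.*, 44(3):669–697, 2015.

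[5] R. Gurjar, A. Korwar, and N. Saxena. Identity testing for constant-width, and any-order, read-once oblivious arithmetic branching programs. *Theory of Computing*, 13(2):1–21, 2017.

[6] Z. Guo and R. Gurjar. Improved explicit hitting-sets for ROABPs. In *Proc. APPROX/RANDOM*, 2020.

[7] M. Jansen, Y. Qiao, and J. Sarma M.N. Deterministic identity testing of read-once algebraic branching programs, 2009. arXiv:0912.2565.

[8] D. Minahan and I. Volkovich. Complete derandomization of identity testing and reconstruction of read-once formulas. In *Proc. 32nd CCC*, 2017.

[9] OpenAI. One rational matrix hitting point for noncommutative formulas, 2026. Preprint, github.com/openai/math.

[10] S. Bhardwaj, F. Lakhani, P. Mukhopadhyay, R. Saptharishi, P. Shastri, and A. K. Sinhababu. Hitting sets from derivations: Waring rank and noncommutative ABPs, 2026. arXiv:2609.34436.

[11] K. Mulmuley, U. Vazirani, and V. Vazirani. Matching is as easy as matrix inversion. *Combinatorica*, 7:105–113, 1987.

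[12] D. van Melkebeek and G. Prakriya. Derandomizing isolation in space-bounded settings. *SIAM J. Comput.*, 48(3), 2019.

[13] W. Hoza. NL = UL, 2026. Preprint.

[14] A. Pavan and N. V. Vinodchandran. $\mathrm{LogCFL}=\mathrm{UAux}(O(\log n),\mathrm{poly}(n))$, 2026. arXiv:2611.30892.

[15] L. E. Celis, O. Reingold, G. Segev, and U. Wieder. Balls and bins: smaller hash families and faster evaluation. *SIAM J. Comput.*, 42(3), 2013.

[16] E. Upfal. Efficient schemes for parallel communication. *J. ACM*, 31(3), 1984.

[17] F. Barthe. On a reverse form of the Brascamp–Lieb inequality. *Invent. Math.*, 134, 1998.

[18] J. Forster. A linear lower bound on the unbounded error probabilistic communication complexity. *J. Comput. Syst. Sci.*, 65(4), 2002.

[19] D. Doron, J. Murtagh, S. Vadhan, and D. Zuckerman. Spectral sparsification via bounded-independence sampling. In *Proc. 47th ICALP*, 2020.

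## A Proof of Lemma 4

The proof combines the scaling of Barthe [17] and Forster [18] with a second-moment bound for sampled matrices, in the spirit of [19].

Put $k=T^5$, and call $c$ the *color* of the vectors in $\Psi_c$. Repeat the following $(\rho+1)k$ times: from the vectors of the remaining colors choose a basis of their span, and remove the at most $\rho$ colors used. Let $H$ be the set of removed colors.

The successive spans decrease, so $k$ of them equal one space $E$. This space contains $\Psi_c$ for all $c\notin H$, and it has bases $B_1,\dots,B_k$ with pairwise disjoint sets of colors. We may assume $E\ne0$. It suffices to show that, with the required probability, the vectors of these bases with colors in $S$ span $E$.

The coordinates of these vectors in a basis of $E$ generate a finitely generated field of characteristic zero, which embeds in $\mathbb C$. Ranks do not change under this embedding, so we may work in $\mathbb C^{\dim E}$.

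Introduce a real variable $y_v$ for each vector $v$ of each basis, and put
$$A(y)=\sum_ve^{y_v}vv^*,\qquad\phi(y)=\ln\det A(y)-\frac1k\sum_vy_v.$$
By the Cauchy–Binet formula, $\det A(y)\ge|\det B_i|^2\exp(\sum_{v\in B_i}y_v)$ for every $i$. Averaging the logarithms shows that $\phi$ is bounded below. So $\phi(y)+k^{-1}\sqrt{1+\|y\|_2^2}$ attains a minimum, and at that point
$$e^{y_v}v^*A(y)^{-1}v-\frac1k=\frac{\partial\phi}{\partial y_v}\le\frac1k\qquad\text{for all }v.$$
Replace each $v$ by $e^{y_v/2}A(y)^{-1/2}v$. This does not change which subsets span. Now $\sum_vvv^*=\mathrm{Id}$ and $\|v\|_2^2\le2/k$.

Let $R_c$ be the sum of $vv^*$ over the basis vectors of color $c$. These matrices are positive semidefinite, they sum to $\mathrm{Id}$, and $\mathrm{tr}\,R_c\le2\rho/k$. Put $X=T\sum_{c\in S}R_c-\mathrm{Id}$. By the covariance bound of Lemma 3,
$$\mathbb E\,\mathrm{tr}\,X^2\le T\sum_c\mathrm{tr}\,R_c^2+T^{-4}\sum_{c,c'}\mathrm{tr}(R_cR_{c'})\le\frac{2T\rho^2}k+\frac\rho{T^4}\le\frac{3\rho^2}{T^4}.$$
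If the sampled vectors do not span, then $X$ has the eigenvalue $-1$, so $\mathrm{tr}\,X^2\ge1$. Markov's inequality completes the proof. □
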